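\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\title[Stochasticized Pipe Dreams]{Stochasticized Pipe Dreams and the Limit Shape of the Schubert--Cauchy Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we find the limit shape of the random permutation defined by the Cauchy identity for Schubert polynomials. The limit compares the abscissa and the modulus of a uniform point of a disc. It has a frozen region, as conjectured by Morales--Pak--Panova, but the boundary is a rescaled cycloid rather than the predicted parabola. We also find the limiting trajectories of the pipes in the associated reduced pipe dream. The proof stochasticizes the nil-Coxeter solution to the Yang-Baxter equation, first on a staircase and then on a cylinder, where the speeds of the pipes can be computed.
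\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Random reduced words are difficult to analyze because their defining constraint, that two wires cross at most once, is not local. The main success in the subject concerns uniformly random reduced words for the longest permutation, or \emph{sorting networks}. Their scaling limit was conjectured by Angel--Holroyd--Romik--Vir\'ag \cite{AHRV} and established by Dauvergne \cite{Dau}, following \cite{ADHV,DV,GR}.

Schubert calculus supplies lattice versions of these objects, the \emph{reduced pipe dreams} (or rc-graphs) of \cite{BB,FK}. If double crossings are permitted and then resolved by the Demazure product, a random pipe dream becomes a stochastic vertex model. Limit shapes in that setting were found by Morales--Panova--Petrov--Yeliussizov \cite{MPPY}, Defant \cite{Def}, and Tikhonov \cite{Tik}. For random reduced pipe dreams, what is known about the limiting permutation comes from simulations \cite{APP,MPP}.

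Here we solve one such model, the one introduced in \cite[Section 4.4]{MPP}. We start from the \emph{stochasticization} procedure of Aggarwal--Borodin--Bufetov \cite{ABB}. When one side of a Yang-Baxter equation is frozen, dividing by it produces stochastic weights, which differ from the original ones by a correction that telescopes to the boundary. In our setting the correction depends on a whole permutation, so the resulting Markov chains are not local, but their large scale behavior can still be computed.

\subsection{The Limiting Permutation}

Let $\omega_n\in S_n$ be the longest permutation, and let $\Upsilon_w=\mathfrak{S}_w(1,\ldots,1)$ be the principal specialization of the Schubert polynomial of $w$.

\begin{definition}
The \emph{Schubert--Cauchy measure} on $S_n$ is $\mathbb{P}_n(w)=2^{-\binom n2}\Upsilon_w\Upsilon_{w\omega_n}$.
\end{definition}

This is a probability measure by the Cauchy identity $\sum_w\mathfrak{S}_w(x)\mathfrak{S}_{w\omega_n}(y)=\prod_{i+j\le n}(x_i+y_j)$. It is the law of the permutation read from one half of a uniformly random double rc-graph of $\omega_n$. Morales--Pak--Panova \cite[Section 4.4]{MPP} conjectured that its permutation matrix has a parabolic frozen region. To our knowledge, neither a frozen region nor a limit shape had been shown to exist.

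Let $\Phi(x)=\frac2\pi\int_{-1}^x\sqrt{1-s^2}\,ds$, so that $\Phi(-\cos\theta)=(\theta-\sin\theta\cos\theta)/\pi$ for $\theta\in[0,\pi]$.

\begin{thm}\label{main}
Let $w$ have law $\mathbb{P}_n$, and let $Z$ be uniform in the unit disc of $\mathbb{C}$. As $n\to\infty$, the measure $\frac1n\sum_i\delta_{(i/n,\,w(i)/n)}$ converges weakly, in probability, to the law of
\[
\big(\Phi(\re Z),\;1-|Z|^2\big).
\]
The support of this law is the part of $[0,1]^2$ below the arch
\begin{equation}\label{arch}
\Big(\frac{t-\sin t}{2\pi},\;\frac{1-\cos t}{2}\Big),\qquad 0\le t\le2\pi.
\end{equation}
\end{thm}

Thus the region above \eqref{arch} is frozen, in the sense that it contains $o(n)$ points. Its boundary is not a parabola, since it leaves the origin like $x^{2/3}$.

\subsection{Trajectories of the Pipes}

A \emph{row} is a set $R\subset\Z$, identified with the word listing its elements in decreasing order. Words act from left to right on \emph{pipes} placed at the integers, the letter $i$ exchanging the pipes in positions $i$ and $i+1$. In particular, a row moves the pipe in position $i$ up if and only if $i\in R$, and then by exactly one.

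A \emph{pipe dream} of size $n$ is a sequence of rows $(R^1,\ldots,R^{n-1})$ with $R^b\subseteq\{1,\ldots,b\}$. It is \emph{reduced} if no two pipes are exchanged twice. For $i\le b$, let $X_i(b)$ be the position of the pipe started from $i$ at \emph{time} $b$, that is, after $R^1,\ldots,R^{b-1}$. The permutation $w$ of the pipe dream is defined by $w(n+1-i)=n+1-X_i(n)$. This is the usual notion, with rows counted from the shortest one and positions measured from the hypotenuse, so $w$ has $\Upsilon_w$ reduced pipe dreams.

For $0<a\le b$ and $s\in[0,1]$, set
\begin{equation}\label{gamma}
\gamma_{a,s}(b)=b\big(1-(1-s^2)\sin^2\theta\big),\qquad\text{where }\Phi(-\cos\theta)=a/b.
\end{equation}

\begin{thm}\label{traj}
Sample $w$ from $\mathbb{P}_n$, then a uniform reduced pipe dream of $w$, and an independent uniform $I\in\{1,\ldots,n\}$. There are random variables $U_n\in[0,1]$ such that $(I/n,U_n)$ converges in law to a uniform point of $[0,1]^2$, and
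\[
\max_{I\le b\le n}\big|n^{-1}X_I(b)-\gamma_{I/n,U_n}(b/n)\big|\longrightarrow0\qquad\text{in probability}.
\]
\end{thm}

We do not treat fluctuations, nor the measure proportional to $\Upsilon_w$ studied in \cite{APP}.

Several ideas below come from earlier work. Reading a word locally from a staircase tableau is the method of \cite{ADHV,GR}. Local speeds, and curves crossed by as few wires as possible, are central to \cite{Dau,DV}. Those papers use the stationarity of sorting networks in time, which our model lacks. We instead compute the speeds on a cylinder. For this we use reduced random walks on affine permutations \cite{Lam15,LT} and the relation between $k$-Schur functions, Toeplitz minors, and Jacobi matrices \cite{LS,Rie}. The main new steps are the identification of the relevant walk (Lemma \ref{central}) and the evaluation of its speeds (Theorem \ref{flux}).

\subsection{Outline}

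In Section \ref{Stair} we stochasticize the rows of a pipe dream, which couples all the measures $\mathbb{P}_n$. In Section \ref{Local} we show that the resulting model has the same local limit as a model on a cylinder, whose speeds are found in Section \ref{Cylinder}. Theorems \ref{main} and \ref{traj} are proved in Section \ref{Global}.

\section{A Stochasticized Pipe Dream}\label{Stair}

In this section we construct a Markov chain that builds a pipe dream row by row. It lets us treat any block of consecutive rows as the last rows of a smaller copy of the model.

\subsection{Stochasticizing a Row}

The nil-Coxeter algebra of $S_n$ has generators $u_1,\ldots,u_{n-1}$, which satisfy the braid and commutation relations and $u_i^2=0$. It has a basis $(u_v)_{v\in S_n}$, and we write $[v]$ for the coefficient of $u_v$. The elements $\rr_i(x)=1+xu_i$ satisfy $\rr_i(x)\rr_i(y)=\rr_i(x+y)$ and the Yang-Baxter equation
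\begin{equation}\label{ybe}
\rr_i(x)\rr_{i+1}(x+y)\rr_i(y)=\rr_{i+1}(y)\rr_i(x+y)\rr_{i+1}(x).
\end{equation}
Put $\rr_i=\rr_i(1)$, $A_j=\rr_{n-1}\rr_{n-2}\cdots\rr_j$, and $T=A_1A_2\cdots A_{n-1}$. Then $[w]T=\Upsilon_w$; see \cite{FK,FS}.

\begin{definition}
For $v\in S_b$, define the \emph{stochastic correction} $C_b(v)=\Upsilon_{\omega_bv^{-1}}$. For $R\subseteq\{1,\ldots,b\}$, define the \emph{stochasticized weight}
\[
\mathcal{S}_b(v,R)=\mathbf{1}_{\ell(vR)=\ell(v)+|R|}\,\frac{C_{b+1}(vR)}{2^bC_b(v)}.
\]
\end{definition}

The manipulation in the next proof is due to Fomin--Kirillov \cite{FK}.

\begin{prop}
For each $v\in S_b$, we have $\sum_R\mathcal{S}_b(v,R)=1$.
\end{prop}

\begin{proof}
Let $n=b+1$ and $I_j=\rr_j\rr_{j+1}\cdots\rr_{n-1}$, with $I_n=A_n=1$. Since $[\omega_n](yu_i)=[\omega_n](u_{n-i}y)$ for every $y$, the sum of the numerators is
\[
[\omega_n](Tu_vA_1)=[\omega_n](I_1Tu_v)=[\omega_nv^{-1}](I_1T).
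\]
By \eqref{ybe} and descending induction on $j$, we have $I_jA_j=A_{j+1}\rr_j(2)I_{j+1}$. Pushing the line $I_1$ through $T$ therefore gives
\[
I_1T=A_2\rr_1(2)\cdot A_3\rr_2(2)\cdots A_n\rr_{n-1}(2).
\]
In a word for $\omega_nv^{-1}$, the pipe started from $1$ ends at $n$. It moves up at most once in each of these $n-1$ rows, so it is frozen: it uses every factor $\rr_j(2)$, with total weight $2^b$. Deleting this pipe leaves an arbitrary one of the $\Upsilon_{\omega_bv^{-1}}$ subwords for $\omega_bv^{-1}$ in the analog of $T$ for $S_b$.
\end{proof}

\subsection{Properties of the Stochasticized Weights}

Sample $R^1,R^2,\ldots$ successively, choosing $R^b$ with probability $\mathcal{S}_b(R^1\cdots R^{b-1},R^b)$.

\begin{cor}\label{consistent}
For every $n$, the following hold.
\begin{enumerate}
\item The sequence $(R^1,\ldots,R^{n-1})$ has the law of the pipe dream in Theorem \ref{traj}.
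\item Let $(\hat R^0,\ldots,\hat R^{n-1})$ be uniform among sequences of $n$ rows in $\{1,\ldots,n-1\}$ that form a reduced word for $\omega_n$. Then $(\hat R^b\cap[1,b])_{1\le b<n}$ has this law as well.
\end{enumerate}
\end{cor}

\begin{proof}
The corrections telescope, so a reduced pipe dream with product $v$ has probability $2^{-\binom n2}C_n(v)$. Its permutation is $w=\omega_nv^{-1}\omega_n$, so $C_n(v)=\Upsilon_{w\omega_n}$. This gives (1). The commutation relations alone give $A_1^n=T\cdot\rr_1(\rr_2\rr_1)\cdots(\rr_{n-1}\cdots\rr_1)$. Hence a reduced pipe dream with product $v$ extends to $(\hat R^b)$ in $[\omega_nv^{-1}]T=C_n(v)$ ways, which gives (2).
\end{proof}

\section{The Local Limit}\label{Local}

In this section we express the last rows of the pipe dream through a tableau, and we compare this tableau with a periodic one.

\subsection{Tableaux in a Half-Plane}

Let $\B=\{(i,j)\in\Z^2:i+j\le0\}$, drawn in matrix coordinates. We identify $i\in\Z$ with the \emph{corner} $(i,-i)$; translation means translation by $(1,-1)$. A \emph{shape} is a subset of $\B$ closed under moving up and left. A \emph{$k$-tableau} is a chain of shapes $\B=\mu_0\supseteq\cdots\supseteq\mu_k$ in which each $H_s=\mu_{s-1}\setminus\mu_s$ is a horizontal strip, meaning that it has at most one cell in each column. We call $\mu_k$ the \emph{inner shape}, and we give $k$-tableaux the product topology. The outermost strip $H_1$ is a set of corners, so it is also a vertical strip.

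Suppose that a finite vertical strip lies just outside a finite horizontal strip. \emph{Switching} \cite{BSS} slides the horizontal strip outward, by jeu de taquin, into the cells of the vertical one, from top to bottom. The result is a vertical strip lying just inside a horizontal one. This operation is invertible. It preserves the union of the strips, acts separately on each connected component of the union, and preserves the size of each strip in each component. It therefore extends to infinite strips whose union has finite components.

\begin{definition}
Given a $k$-tableau $S$, regard $H_1$ as a vertical strip and switch it successively with $H_2,\ldots,H_k$. This produces a $(k-1)$-tableau $\partial S$ and a vertical strip just inside it. The \emph{rows} of $S$ are $R_1,\ldots,R_k$, where $R_s$ is the outermost strip of $\partial^{s-1}S$. The \emph{word} of $S$ is $R_k\cdots R_1$. We call $S$ \emph{regular} if all the switches needed here meet only finite components.
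\end{definition}

The rows are continuous functions of $S$ at every regular $S$.

The staircase $\delta_n=(n-1,\ldots,1)$ fits along the boundary of $\B$. Given a standard tableau $Q$ of shape $\delta_n$, \emph{promotion} removes the largest entry, slides the hole to the cell $(1,1)$, and puts a new smallest entry there. Promote repeatedly, each time recording the row index of the largest entry, and write the first $\binom n2$ indices from right to left. Call this word $\Gamma(Q)$.

\begin{prop}[Edelman--Greene \cite{EG}]\label{eg}
The map $\Gamma$ is a bijection onto the reduced words for $\omega_n$. Promotion deletes the last letter $i$ and prefixes the letter $n-i$. The locations of the entries $1,\ldots,t$ of $Q$ depend only on the first $t$ letters. The $(t+1)$-st letter is smaller than the $t$-th if and only if $t+1$ lies strictly to the right of $t$.
\end{prop}

Hence the sequences $(\hat R^b)$ of Corollary \ref{consistent} correspond, through standardization, to the semistandard tableaux of shape $\delta_n$ with entries at most $n$. The $k$ largest values of such a tableau form a finite $k$-tableau $S$. Promoting $|H_1|$ times slides into the cells of $H_1$ from top to bottom, so it acts on $S$ as $\partial$. Therefore
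\begin{equation}\label{rows}
R_s=\hat R^{n-s},\qquad1\le s\le k.
\end{equation}

\subsection{Periodic Tableaux}

From now on we fix $\alpha\in(0,\pi/2)$ and set $\lambda=\tan\alpha$. Let $m\ge3$. We call a tableau \emph{periodic} if it is invariant under $m$ translations and each strip has fewer than $m$ cells per period. Sizes are always counted per period. Periodic tableaux are regular, since an infinite component would contain at least $2m$ cells per period.

We encode a shape by particles: the column of the corner $i$ gives a particle at $2i-1-d$, where $d$ is the number of cells removed from that column. Removing a horizontal strip moves each particle down by $0$ or $1$. For a periodic shape $\mu$ with particles $y_1<\cdots<y_m$ in a period, let $\varphi(\mu)$ be proportional to $\prod_{i<j}\sin\frac{\pi(y_j-y_i)}{2m}$, with $\varphi(\B)=1$. Put
\[
\zeta_j=e^{\pi\ii(2j-m-1)/2m},\qquad h_r=e_r(\zeta_1,\ldots,\zeta_m),\qquad f(x)=\sum_{r=0}^{m-1}h_rx^r.
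\]
Then $\varphi$ is proportional to $\det[\zeta_j^{-y_i}]$, which vanishes when two particles collide modulo $2m$. Thus
\begin{equation}\label{eigen}
\sum_{\mu'}\varphi(\mu')=h_r\varphi(\mu),
\end{equation}
where $\mu\setminus\mu'$ runs over horizontal strips of size $r$. The same identity holds for vertical strips, because $\varphi$ is unchanged by reflection and by exchanging particles with holes.

\begin{definition}
Let $\mathsf{P}_{\alpha,m}$ assign probability $\lambda^{|\B\setminus\mu_k|}\varphi(\mu_k)f(\lambda)^{-k}$ to each periodic $k$-tableau.
\end{definition}

By \eqref{eigen}, the strip sizes are independent and equal $r$ with probability $h_r\lambda^r/f(\lambda)$. The map sending $S$ to $\partial S$ and the remaining vertical strip is a bijection. So \eqref{eigen} for vertical strips shows that $\partial S$ again has law $\mathsf{P}_{\alpha,m}$. Hence \emph{the sequence $R_1,R_2,\ldots$ is stationary}.

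Since $\re\zeta_j>0$, we have $f(\lambda)+\lambda^m=\prod_j(1+\lambda\zeta_j)\ge(1+\lambda^2)^{m/2}$. Thus $\lambda^m/f(\lambda)$ is exponentially small in $m$, and
\begin{equation}\label{density}
\lim_{m\to\infty}\frac{\lambda f'(\lambda)}{mf(\lambda)}=\frac1\pi\int_{-\pi/2}^{\pi/2}\frac{\lambda e^{\ii\phi}}{1+\lambda e^{\ii\phi}}\,d\phi=\frac{2\alpha}\pi.
\end{equation}

\subsection{Convergence}

The tableaux in \eqref{rows} are the half-hexagon tilings of \cite{NY}. Kernels similar to the one below appear in \cite{GP}.

\begin{prop}\label{local}
Fix $k$. The following two laws on $k$-tableaux have the same weak limit $\mathsf{P}_\alpha$.
\begin{enumerate}
\item The $k$ outer strips of a uniform semistandard tableau of shape $\delta_n$ with entries at most $n$, seen from the corner in row $i_n$, as $n\to\infty$ and $i_n/n\to\sin^2\alpha$.
\item The law $\mathsf{P}_{\alpha,m}$, as $m\to\infty$.
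\end{enumerate}
The limit is translation invariant, mixing, and almost surely regular. Consequently the rows also converge in law. Under $\mathsf{P}_\alpha$, each row has density $2\alpha/\pi$.
\end{prop}

\begin{proof}
Each particle of $\mu_s$ lies within $s$ of its starting point, so a block of consecutive particles has length at most $s+1$. The tableau is therefore a local function of the occupied sites $(s,y)$, and it suffices to study these.

In (1), the particles of $\mu_0$ are the odd numbers $p\in[1,2n-3]$. The weight of a chain is the number of fillings of $\mu_k$, namely $\det\big[\binom{n-k}{y_j-i}\big]$ with $0\le i\le n-2$. By the Eynard--Mehta theorem \cite{BR}, the occupied sites form a determinantal process with kernel
\begin{equation}\label{kernel}
K(s,y;t,y')=\sum_{p\text{ odd}}\binom s{p-y}g_{p,t}(y')-\mathbf{1}_{s>t}\binom{s-t}{y'-y}.
\end{equation}
Here $g_{p,t}(y)$ is the coefficient of $w^y$ in $L_p(w)(1+w)^{-t}$, and $L_p$ is the polynomial of degree at most $2n-2$ that is divisible by $(1+w)^n$ and has odd part $w^p$.

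To find $L_p$, let $F(z)=2z^p(1-z^2)^{-n}$, and let $P$ be its principal part at $1$. Since $F$ is odd and is $O(z^{-3})$ at infinity, we have $F(z)=P(z)-P(-z)$ and $P(z)=O(z^{-2})$. Hence $L_p=(1-w^2)^nP$. Cauchy's formula gives
\[
L_p(w)=2w^p\mathbf{1}_{\re w>0}+\frac{(1-w^2)^n}{2\pi\ii}\int_{-\ii\infty}^{\ii\infty}\frac{F(z)\,dz}{z-w}.
\]
Let $p$ and $y$ be within $O(1)$ of $2i_n$. The function $G(r)=r^p(1+r^2)^{-n}$ is maximal at a point $\lambda_n$ that tends to $\lambda$. We extract the coefficient $g_{p,t}(y)$ on the circle $|w|=\lambda_n$, where $|1-w^2|^n|1+w|^{-t}\le C(1+\lambda_n^2)^n$. The integrand of the resulting double integral is at most $CG(|z|)/\big(G(\lambda_n)|z-w|\big)$. The ratio $G(r)/G(\lambda_n)$ is at most $C/(1+r)$ and tends to $0$ for $r\ne\lambda$, so the double integral tends to $0$ by dominated convergence. Thus
\begin{equation}\label{glimit}
g_{p,t}(y)\longrightarrow\frac1\pi\int_{-\pi/2}^{\pi/2}(\lambda e^{\ii\phi})^{p-y}(1+\lambda e^{\ii\phi})^{-t}\,d\phi.
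\end{equation}

In (2), allowing strips of size $m$ changes the law by at most $k\lambda^m/f(\lambda)$ in total variation. The weight of a chain is then proportional to $\det[(\lambda\zeta_j)^{-y_i}]$. The Eynard--Mehta theorem applies on the cylinder, because $\zeta_j^{2m}=(-1)^{m-1}$ cancels the sign of a cyclic permutation of the particles. In a bounded window it gives \eqref{kernel} with
\[
g_{p,t}(y)=\frac1m\sum_{j=1}^m(\lambda\zeta_j)^{p-y}(1+\lambda\zeta_j)^{-t};
\]
indeed, $g_{p,0}(p')=\mathbf{1}_{p=p'}$ for odd $p,p'$ in one period. These are Riemann sums for \eqref{glimit}, so the two limits agree.

In the limit, $\lambda^{y'-y}K(s,y;t,y')\to0$ as $|y-y'|\to\infty$, which implies mixing. By \eqref{density}, each strip has $2\alpha/\pi$ cells per corner on average. Switching preserves this density whenever the components are finite. An infinite component meets every diagonal $\{j-i=\mathrm{const}\}$ in a half-line, so it has at least $2$ cells per corner. Since $4\alpha/\pi<2$, the ergodic theorem and induction on the number of switches give regularity, and also the density of the rows.
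\end{proof}

\section{A Stochastic Model on a Cylinder}\label{Cylinder}

In this section we compute the speeds of the pipes under $\mathsf{P}_{\alpha,m}$. For $\rho\in[0,1]$, define $\theta\in(0,\pi)$ and $\eps\in[0,\pi/2)$ by
\begin{equation}\label{angles}
\sin\alpha\cos\pi\rho=-\cos\theta,\qquad\sin\alpha\sin\pi\rho=\sin\theta\sin\eps,\qquad\cos\alpha=\sin\theta\cos\eps,
\end{equation}
and set
\[
J(\alpha,\rho)=\frac{\theta\sin\eps}\pi.
\]
At fixed $\alpha$, we have $\tan\eps=\lambda\sin\pi\rho$ and $\partial_\rho\theta=-\pi\sin\eps$, and $\theta$ runs from $\pi/2+\alpha$ to $\pi/2-\alpha$. It follows that
\begin{equation}\label{Jfacts}
\int_0^1J\,d\rho=\frac\alpha\pi,\qquad-\partial_\rho J=1-\cos^2\eps\,(1-\theta\cot\theta).
\end{equation}
Let $\xi(k)$ be the displacement of the pipe started from $0$ under the word $R_k\cdots R_1$.

\begin{thm}\label{flux}
For all $k\ge1$, $y\in\mathbb{R}$, and $\rho\in(0,1)$,
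\[
\liminf_{m\to\infty}\E_{\alpha,m}\big(\xi(k)/k-y\big)_+\ge J(\alpha,\rho)-(1-\rho)y.
\]
\end{thm}

We establish this theorem in Section \ref{ProofFlux}.

\subsection{The Stochastic Correction}

A periodic row is a proper subset of $\Z/m\Z$. It represents an element of the affine symmetric group, written as a cyclically decreasing word: $i+1$ precedes $i$ whenever both occur.

\begin{lem}\label{central}
Let $\mathcal{N}(W,\mu)$ be the number of periodic tableaux with sequence of rows $W$ and inner shape $\mu$. It vanishes unless the word of $W$ is reduced. In that case it depends only on $\mu$ and on the affine permutation represented by $W$.
\end{lem}

\begin{proof}
Empty rows correspond to empty strips, so they may be inserted or deleted. Consider two moves on a pair of consecutive rows $(R_{j+1},R_j)$.
\begin{enumerate}
\item[(a)] If they are disjoint and their union is not all of $\Z/m\Z$, replace them by another disjoint pair with the same union and product.
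\item[(b)] Exchange $(\{i\},\{i,i+1\})$ with $(\{i,i+1\},\{i+1\})$.
\end{enumerate}
These moves split rows into single letters and generate the commutation and braid relations. By Tits' solution of the word problem, it suffices to show that they preserve $\mathcal{N}$, and that $R_{j+1}=R_j=\{i\}$ is impossible.

First let $j=1$. Switching preserves $H_1\cup H_2$ and does not move a corner of $H_2$. So $H_1\cup H_2$ consists of the corners in $R_1\cup R_2$ and of $|R_1\cap R_2|$ other cells. Any other cell forces two consecutive corners into $H_1\cup H_2$, which excludes $R_2=R_1=\{i\}$. In case (a), the union consists of corners, and any splitting of it gives a tableau. In case (b), it consists of the corners $i,i+1$ and the cell adjacent to both. This set has two splittings, and their rows are the two pairs in (b). In either case we perform the move on the tableau by keeping $H_1\cup H_2$ and taking the new $R_1$ as outermost strip.

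For general $j$, apply $\partial^{j-1}$ and remember the $j-1$ vertical strips. Then modify the two outermost strips as above, and switch the vertical strips back. This operation $S\mapsto\tilde S$ is invertible and preserves $\mu$. It remains to check that it changes no row other than $R_j$ and $R_{j+1}$.

Suppose first that $S$ is finite, and that the move is made only between two letters absent from $R_j\cup R_{j+1}$. Standardize $S$, and complete it to a standard staircase tableau $Q$ by any inner filling. Let $Q_1$ be obtained from $Q$ by $|R_1|+\cdots+|R_{j-1}|$ promotions, so that $\Gamma(Q_1)$ ends in $R_{j+1}R_j$. The move turns $\Gamma(Q_1)$ into another reduced word $\Gamma(\tilde Q_1)$. By Proposition \ref{eg}, $\tilde Q_1$ agrees with $Q_1$ off the two outermost strips, so it is the modification of $Q_1$ described above. Now undo the promotions. The holes cross the inner filling in the same way for $Q_1$ and $\tilde Q_1$, so the outer strips of the resulting tableau $\tilde Q$ form $\tilde S$. By Proposition \ref{eg} again, $\Gamma(\tilde Q)$ differs from $\Gamma(Q)$ only by the move.

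For periodic $S$, restrict $S$ to larger and larger staircases, and make the move on growing intervals in their middle. Every switch in the construction of $\tilde S$ and of its rows meets only finite components, so the claim passes to the limit.
\end{proof}

For an affine permutation $v$, put $C(v)=\sum_\mu\mathcal{N}(v,\mu)\varphi(\mu)\ge0$. By Lemma \ref{central}, a reduced sequence of $k$ rows with product $v$ has probability
\begin{equation}\label{wordlaw}
\lambda^{\ell(v)}C(v)f(\lambda)^{-k}.
\end{equation}
So the rows under $\mathsf{P}_{\alpha,m}$ form a stochasticization of the weights $\rr_i(\lambda)$ on the cylinder, with correction $C$.

\subsection{Mean Speeds}

In the affine nil-Coxeter algebra, let $\mathbf{h}_r$ be the sum of all rows of size $r<m$. We use the following facts about $k$-Schur functions, with $k=m-1$.
\begin{itemize}
\item The elements $\mathbf{h}_1,\ldots,\mathbf{h}_{m-1}$ commute and are algebraically independent. The algebra they generate has a basis $(\mathbf{s}_\kappa)$, indexed by the dominant alcoves, and each $\mathbf{s}_\kappa$ is a nonnegative combination of the $u_v$ \cite{Lam06,Lam08}.
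\item Each $\mathbf{h}_r\mathbf{s}_\kappa$ is a sum of basis elements. For $r=1$, these are the covers of $\kappa$ in the weak order \cite{LM}.
\item For $1\le a<m$, let $\boldsymbol{\Delta}_a=\det[\mathbf{h}_{m-a-i+j}]_{i,j=1}^a$. Multiplication by $\boldsymbol{\Delta}_a$ maps basis elements to basis elements. Every basis element factors as $\mathbf{s}_\kappa=\mathbf{s}_{\tilde\kappa}\prod_a\boldsymbol{\Delta}_a^{n_a}$, with $\tilde\kappa$ in a fixed finite set \cite{LM}.
\item The element $\boldsymbol{\Delta}_a$ is the sum of the $u_v$ over those $v$ that move $a$ residue classes of pipes down by $m-a$ and the others up by $a$ \cite{BBTZ}.
\end{itemize}
Let $\Delta_a$ be the same determinant in the numbers $h_r$, and put $\Delta_0=\Delta_m=1$. By the hook-content formula, the Schur function of a partition in the $m\times m$ square specializes to
\begin{equation}\label{hook}
\prod_{\text{cells}}\frac{\cos(\pi\cdot\mathrm{content}/2m)}{\sin(\pi\cdot\mathrm{hook}/2m)}>0.
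\end{equation}
Below, $\delta$ denotes the derivative along an arbitrary variation of $(h_1,\ldots,h_{m-1})$ at this point.

\begin{lem}\label{max}
For $1\le r<m$, we have $|\delta\log h_r|\le\max_a|\delta\log\Delta_a|$.
\end{lem}

\begin{proof}
Let $D(a,b)$ be the Schur function of the rectangle with $a$ rows and $b$ columns. The Desnanot--Jacobi identity reads
\[
D(a,b)^2=D(a+1,b)D(a-1,b)+D(a,b+1)D(a,b-1).
\]
So inside the triangle $\{a,b\ge0,\ a+b\le m\}$, the quantity $\delta\log D$ is an average of its four neighbors, with positive weights. It vanishes on the axes and equals $\delta\log\Delta_a$ on the hypotenuse. Since $h_r=D(1,r)$, the maximum principle gives the lemma.
\end{proof}

In particular, the $\log\Delta_a$ are local coordinates. So there are unique numbers $\nu_a$ such that
\begin{equation}\label{nu}
\delta\log f(\lambda)=\sum_{a=1}^{m-1}\nu_a\,\delta\log\Delta_a
\end{equation}
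for all variations. Define $J_j=\sum_a\nu_a\big(\min\{j,a\}-ja/m\big)$. Equivalently, $J_0=J_m=0$ and $\nu_a=2J_a-J_{a-1}-J_{a+1}$.

\begin{prop}\label{speeds}
We have $\nu_a\ge0$ for all $a$. Moreover, for all $k$, $y$, and $j$,
\[
\E_{\alpha,m}\big(\xi(k)/k-y\big)_+\ge J_j-(1-j/m)y.
\]
\end{prop}

\begin{proof}
Extend $C$ linearly by $C(u_v)=C(v)$. The law of the strip sizes and \eqref{wordlaw} give $C(\mathbf{h}_{r_1}\cdots\mathbf{h}_{r_t})=h_{r_1}\cdots h_{r_t}$. Thus $s_\kappa=C(\mathbf{s}_\kappa)\ge0$ is the value of the polynomial $\mathbf{s}_\kappa$ at $(h_r)$.

In fact $s_\kappa>0$. Otherwise, multiplying repeatedly by $\mathbf{h}_1$ would show that $s_{\kappa'}=0$ for all $\kappa'$ above $\kappa$. These include the translates of the fundamental alcove by deep dominant coweights, for which $s_{\kappa'}$ is a product of the positive numbers $\Delta_a$.

Expand $\big(\sum_r\lambda^r\mathbf{h}_r\big)^t=\sum_\kappa p_\kappa\mathbf{s}_\kappa$, where $p_\kappa\ge0$. By \eqref{wordlaw}, the product $v$ of $t$ rows can be sampled by choosing $\kappa$ with probability $p_\kappa s_\kappa f(\lambda)^{-t}$, and then choosing $v$ in the support of $\mathbf{s}_\kappa$. Differentiating the identity $f(\lambda)^t=\sum p_\kappa s_{\tilde\kappa}\prod\Delta_a^{n_a}$ gives
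\[
t\,\delta\log f(\lambda)=\sum_a\E[n_a]\,\delta\log\Delta_a+O(1),
\]
where constants may depend on $m$. Hence $\E[n_a]/t\to\nu_a$, and so $\nu_a\ge0$.

An affine permutation whose displacements $\xi_1,\ldots,\xi_m$ are congruent modulo $m$ has length $\frac1m\sum_{i<j}|\xi_i-\xi_j|$. So in a nonzero term of $\prod\boldsymbol{\Delta}_a^{n_a}$, the sets of pipes moved down by the factors are nested. The $m-j$ largest displacements of $v$ therefore sum to $\sum_an_a(m\min\{j,a\}-ja)+O(1)$. By translation invariance,
\[
\liminf_{t\to\infty}\E_{\alpha,m}\big(\xi(t)/t-y\big)_+\ge J_j-(1-j/m)y.
\]
Finally, take $t$ to be a multiple of $k$, and follow a pipe started from a uniform residue class. Its displacement in each block of $k$ rows has the law of $\xi(k)$, since the rows are stationary and permute the residue classes. The proposition follows from the convexity of $x\mapsto(x-y)_+$.
\end{proof}

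\subsection{Proof of Theorem \ref{flux}}\label{ProofFlux}

By Proposition \ref{speeds}, it suffices to show that $J_{\lfloor\rho m\rfloor}\to J(\alpha,\rho)$. We do this by deriving a differential equation from \eqref{nu}.

Define a functional on $\mathbb{R}[z]/(z^m)$ by $\mathcal{L}(z^j)=h_{m-1-j}$. Its $a\times a$ Hankel determinant is $(-1)^{\binom a2}\Delta_a\ne0$, so it has monic orthogonal polynomials $P_0,\ldots,P_{m-1}$, with $\mathcal{L}(P_{a-1}^2)=\pm\Delta_a/\Delta_{a-1}$. After normalizing them over $\mathbb{C}$, multiplication by $z$ becomes a nilpotent, symmetric, tridiagonal matrix $M$. Its entries $y_a=M_{aa}$ and $\beta_a=M_{a,a+1}$ are given by the usual determinantal formulas
\[
\beta_a^2=-q_a,\quad q_a=\frac{\Delta_{a-1}\Delta_{a+1}}{\Delta_a^2},\qquad y_1+\cdots+y_a=\frac{\Delta_a^-}{\Delta_a}\qquad(1\le a<m),
\]
where $\Delta_a^-$ is the Schur function of the $a\times(m-a)$ rectangle with its corner removed. Write $\langle t\rangle=\sin(\pi t/2m)$, so that $2\langle a\rangle\langle m-a\rangle=\langle2a\rangle$. Then \eqref{hook} gives
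\[
q_a=\frac{\langle a\rangle^2\langle m-a\rangle^2}{\langle2a-1\rangle\langle2a\rangle^2\langle2a+1\rangle}=\frac1{4\langle2a-1\rangle\langle2a+1\rangle},\qquad\frac{\Delta_a^-}{\Delta_a}=\frac{\langle a\rangle\langle m-a\rangle}{\langle1\rangle\langle2a\rangle}=\frac1{2\langle1\rangle}.
\]
In particular, $y_a=0$ for $1<a<m$. This vanishing is what makes the model solvable.

For a polynomial $g$, let $f_g$ be the remainder of $gf$ modulo $z^m$, and let $c_a=g(M)_{aa}$. Note that $\sum_ac_a=mg(0)$. If $g(0)=0$, the variation $\delta f=f_g$ has $\delta\mathcal{L}(\cdot)=\mathcal{L}(g\,\cdot)$, and hence $\delta\log(\Delta_a/\Delta_{a-1})=c_a$. Summing by parts in \eqref{nu}, we obtain
\begin{equation}\label{linear}
\sum_{a=1}^{m-1}J_a(c_a-c_{a+1})=\frac{f_g(\lambda)}{f(\lambda)}-g(0).
\end{equation}
This also holds for $g=1$, and therefore for all $g$.

Fix a smooth function $\chi$ with compact support in $(0,1)$, and let $m$ be large. By Lemma \ref{max}, the map $g\mapsto(c_a)$ is injective on $\mathbb{R}[z]/(z^m)$, so there is a $g$ with $c_a=\chi(a/m)$. The same lemma shows that the coefficient of $z^r$ in $f_g$ is $O(mh_r)$. Since $h_{m-1},h_{m-2}\le m^2$ and $\lambda^m/f(\lambda)$ is exponentially small,
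\begin{equation}\label{shift}
f_{z^2g}(\lambda)/f(\lambda)=\lambda^2f_g(\lambda)/f(\lambda)+o(1).
\end{equation}

Let $B=g(M)$, and let $c'_a$ be the diagonal entries of $M^2B=MBM$. Put $t_a=\beta_aB_{a,a+1}$ and $e_a=\beta_{a-1}\beta_aB_{a-1,a+1}$, with $\beta_0=\beta_m=0$ and $q_0=q_m=0$. Since $y_ac_a=0$ for every $a$,
\[
c'_a=-q_{a-1}c_{a-1}-q_ac_{a+1}+2e_a+2y_a(t_{a-1}+t_a).
\]
The $(a,a+1)$ entry of $MB=BM$ gives $e_{a+1}-e_a=-q_a(c_{a+1}-c_a)+(y_a-y_{a+1})t_a$. As $y_at_{a-1}=y_{a+1}t_{a+1}=0$ for $1\le a<m$, we find
\begin{equation}\label{lenard}
c'_a-c'_{a+1}=q_{a+1}c_{a+2}+q_a(c_{a+1}-c_a)-q_{a-1}c_{a-1}.
\end{equation}

Next, the variation $\delta h_r=rh_r$ in \eqref{nu} gives $2\sum_aJ_a=\lambda f'(\lambda)/f(\lambda)$. The sequence $(J_a)$ is concave and nonnegative, so by \eqref{density} it is uniformly bounded. Let $\hat J(\rho)$ be any subsequential limit of $J_{\lfloor\rho m\rfloor}$ on $(0,1)$. Then $\int\hat J=\alpha/\pi$.

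Apply \eqref{linear} to $g$ and to $z^2g$, and use \eqref{shift} and \eqref{lenard}. With $q(\rho)=1/(4\sin^2\pi\rho)$, the limit is
\[
\int_0^1\hat J\,(4q\chi'+2q'\chi)\,d\rho=\lambda^2\int_0^1(\chi-\hat J\chi')\,d\rho.
\]
Since $\chi$ is arbitrary, $(\lambda^2+4q)\hat J'+2q'\hat J=-\lambda^2$ in the sense of distributions. Now $\sin\eps=\lambda(\lambda^2+4q)^{-1/2}$, so this equation says that
\[
(\hat J/\sin\eps)'=-\sin\eps=\theta'/\pi.
\]
Hence $\hat J-J$ is a constant multiple of $\sin\eps$. By \eqref{Jfacts}, both functions have integral $\alpha/\pi$, so $\hat J=J$. \qed

\section{The Limit Shape}\label{Global}

In this section we prove the main results. For any sequence of rows and times $b<b'$, let $N(b,x;b',x')$ be the number of pipes in positions at most $x$ at time $b$ and greater than $x'$ at time $b'$. For $b<b'<b''$, we have
\begin{equation}\label{sub}
N(b,x;b'',x'')\le N(b,x;b',x')+N(b',x';b'',x'').
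\end{equation}
The difference of the two sides is at least the number of pipes whose positions at the three times are $\le x$, $>x'$, and $\le x''$.

A pipe moves up at most once in each row. Hence, for fixed $k$ and $y$, both $N(0,0;k,y)$ and $(\xi(k)-y)_+$ are bounded functions of the letters in a bounded window.

\subsection{Speeds in the Local Limit}

The rows under $\mathsf{P}_\alpha$ are stationary, being limits of stationary sequences. We extend them to a two-sided stationary sequence, indexed in the order in which they act. It is ergodic under translation in space.

\begin{prop}\label{norm}
The function $J(\alpha,\cdot)$ is concave. Under $\mathsf{P}_\alpha$, if $y_k/k\to y$, then $N(0,0;k,y_k)/k$ converges in $L^1$ to
\[
\Lambda(\alpha,y)=\max_{0\le\rho\le1}\big(J(\alpha,\rho)-(1-\rho)y\big).
\]
\end{prop}

\begin{proof}
A row has density less than one, so it acts on $\Z$ by disjoint finite cycles. By translation invariance, the displacement in one row is integrable with mean zero, and the rows seen from a given pipe form a stationary sequence. Let $\xi_j(k)$ be the displacement of the pipe started from $j$. By Birkhoff's theorem, $\xi_j(k)/k$ converges almost surely and in $L^1$ to some $V_j\le1$ of mean zero. The sequence $(V_j)$ is ergodic, so
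\begin{equation}\label{phase}
\frac1k\sum_j\delta_{(j/k,\ \xi_j(k)/k)}\longrightarrow\mathrm{Lebesgue}\otimes\mathrm{Law}(V_0)
\end{equation}
vaguely, in probability. In particular $N(0,0;k,y_k)/k$, which is bounded, tends to $\E(V_0-y)_+$.

Let $\tilde J(\rho)$ be the integral over $[\rho,1]$ of the quantile function of $V_0$. It is concave, and
\[
\E(V_0-y)_+=\max_\rho\big(\tilde J(\rho)-(1-\rho)y\big),\qquad\E(V_0-V')_+=2\int_0^1\tilde J\,d\rho,
\]
where $V'$ is an independent copy of $V_0$. Theorem \ref{flux} and Proposition \ref{local} give $\E(V_0-y)_+\ge J(\alpha,\rho)-(1-\rho)y$ for all $y$. By Legendre duality, $\tilde J\ge J$.

On the other hand, the pipe started from $0$ makes $2\alpha k/\pi$ upward steps on average in $k$ rows. It needs one such step for each $j>0$ with $j+\xi_j(k)<\xi_0(k)$. By \eqref{phase} and Fatou's lemma, $\E(V_0-V')_+\le2\alpha/\pi$. So $\int\tilde J\le\int J$ by \eqref{Jfacts}, and therefore $\tilde J=J$.
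\end{proof}

\subsection{Pipes Crossing a Curve}

We return to the Markov chain of Section \ref{Stair}, and write $N_n(b,x;b',x')=n^{-1}N(\lfloor bn\rfloor,\lfloor xn\rfloor;\lfloor b'n\rfloor,\lfloor x'n\rfloor)$.

\begin{prop}\label{upper}
Let $\gamma$ be a $C^1$ function on $[b_0,b_1]$ with $0<\gamma(b)<b$, and define $\alpha(b)$ by $\gamma(b)=b\sin^2\alpha(b)$. Then
\[
\lim_{n\to\infty}\E\Big(N_n\big(b_0,\gamma(b_0);b_1,\gamma(b_1)\big)-\int_{b_0}^{b_1}\Lambda\big(\alpha(b),\gamma'(b)\big)\,db\Big)_+=0.
\]
\end{prop}

\begin{proof}
Fix $k$, and apply \eqref{sub} along the points $(t,\lfloor n\gamma(t/n)\rfloor)$ with $t\in k\Z$. Each block of $k$ rows contributes a term $N_{\mathrm{block}}=O(k)$, and the incomplete blocks at the ends are negligible.

By Corollary \ref{consistent}, the block containing time $bn$ consists of the last $k$ rows of the model of size $bn+O(k)$. By \eqref{rows} and Proposition \ref{local}, these rows, seen from the curve, converge to those of $\mathsf{P}_{\alpha(b)}$. Writing $\Lambda=\Lambda(\alpha(b),\gamma'(b))$, we obtain
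\[
\limsup_{n\to\infty}\E\big(N_{\mathrm{block}}/k-\Lambda\big)_+\le\max_{|y-k\gamma'(b)|\le2}\E_{\alpha(b)}\big(N(0,0;k,y)/k-\Lambda\big)_+.
\]
The right side is uniformly bounded, and it tends to $0$ as $k\to\infty$ by Proposition \ref{norm}. Integrate over $b$, and let first $n$ and then $k$ tend to infinity.
\end{proof}

We apply this to the curve $\gamma=\gamma_{a,s}$ of \eqref{gamma}, with $0<s<1$. Let $\theta=\theta(b)$ be as there, let $\sin\eps=s$, and define $\alpha(b)$ and $\rho(b)$ by \eqref{angles}. Then $\gamma=b\sin^2\alpha$, as required. Set
\begin{equation}\label{Psi}
\Psi(b)=a-(1-\rho)\gamma+\frac b\pi\sin\theta\cos\theta\sin\eps.
\end{equation}

\begin{lem}\label{action}
We have $\Psi'(b)=\Lambda(\alpha(b),\gamma'(b))$ for $b>a$, and $\Psi(b)\to0$ as $b\downarrow a$.
\end{lem}

\begin{proof}
Differentiating $b(\theta-\sin\theta\cos\theta)=\pi a$ gives $(b\sin^2\theta)'=1-\theta\cot\theta$. So $\gamma'=-\partial_\rho J$ by \eqref{Jfacts}. Since $J$ is concave, the maximum defining $\Lambda$ is attained at $\rho(b)$, and $\Lambda=J-(1-\rho)\gamma'$.

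By \eqref{angles}, $\cot\theta=-\sin\eps\cot\pi\rho$. Along the curve $\eps$ is constant, and differentiating gives $\sin\eps\,d\theta=-\pi\sin^2\alpha\,d\rho$. This says that $b\,dJ+\gamma\,d\rho=0$. Hence $\Lambda$ is the derivative of $bJ-(1-\rho)\gamma$, which equals $\Psi-a+a\sin\eps$. Finally, as $b\downarrow a$ we have $\theta\to\pi$, $\rho\to0$, and $\gamma\to a$.
\end{proof}

Since $N_n(a,a;b,\gamma(b))\le b-\gamma(b)+1/n$, the first part of the curve is negligible. Combining \eqref{sub}, Proposition \ref{upper}, and Lemma \ref{action}, we obtain
\begin{equation}\label{onesided}
\lim_{n\to\infty}\E\big(N_n(a,a;b,\gamma(b))-\Psi(b)\big)_+=0.
\end{equation}

\subsection{Proofs of Theorems \ref{main} and \ref{traj}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathfrak{m}_n=\frac1n\sum_i\delta_{(i/n,\,X_i(n)/n)}$, and let $\mathfrak{m}$ be the law of $(\Phi(\re Z),|Z|^2)$. By the definition of $w$ and the symmetry of $Z$, it suffices to show that $\mathfrak{m}_n\to\mathfrak{m}$. Let $B_n(a,c)$ and $B(a,c)$ be the masses these measures give to $[0,a]\times(c,1]$, so that $B_n(a,c)=N_n(a,a;1,c)$.

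The map $z\mapsto(a,c)=(\Phi(\re z),|z|^2)$ sends the open upper half-disc onto an open set $\mathcal{A}$ with $\mathfrak{m}(\mathcal{A})=1$. Fix such a $z$, write $z=e^{\pi\ii\rho}\sin\alpha$, and define $\theta$ and $\eps$ by \eqref{angles}. Then $\re z=-\cos\theta$, and so $c=\gamma_{a,\sin\eps}(1)$. By \eqref{angles} and \eqref{Psi},
\[
\Psi(1)=a-c\Big(1-\rho+\frac{\sin\pi\rho\cos\pi\rho}\pi\Big)=\Phi(\re z)-|z|^2\,\Phi\Big(\frac{\re z}{|z|}\Big).
\]
The right side is the probability that $\re Z\le\re z$ and $|Z|>|z|$, which is $B(a,c)$. So \eqref{onesided} states that $\E(B_n-B)_+\to0$ at each point of $\mathcal{A}$.

The permutations $w$ and $w\omega_n$ have the same law. Hence $\E B_n(a,c)+\E B_n(1-a,c)\to1-c$. Also $B(a,c)+B(1-a,c)=1-c$, and $\mathcal{A}$ is invariant under $a\mapsto1-a$. The one-sided bound therefore improves to $B_n\to B$ in $L^1$ at each point of $\mathcal{A}$.

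Thus every subsequential limit in law of $\mathfrak{m}_n$ almost surely agrees with $\mathfrak{m}$ on $\mathcal{A}$. Since $\mathfrak{m}(\mathcal{A})=1$, it equals $\mathfrak{m}$. Real values $z=-\cos(t/2)$ give the boundary \eqref{arch}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{traj}]
Fix $b\in(0,1)$. Let $(A,Y,Y')$ be a subsequential limit in law of $(I,X_I(\lfloor bn\rfloor),X_I(n))/n$, conditioned on $I\le bn$. Apply Theorem \ref{main} at sizes $\lfloor bn\rfloor$ and $n$, and note that $|\operatorname{Im}Z|/\sqrt{1-(\re Z)^2}$ is uniform on $[0,1]$ and independent of $\re Z$. We obtain
\[
Y=\gamma_{A,U}(b),\qquad Y'=\gamma_{A,U'}(1),
\]
where each of $U$ and $U'$ is uniform on $[0,1]$ given $A$.

Take rational $a\in(0,b)$ and $s\in(0,1)$, and apply \eqref{sub} along $\gamma_{a,s}$ at times $a$, $b$, and $1$. By the proof of Theorem \ref{main}, the left side tends to $\Psi(1)$ and the first term on the right tends to $\Psi(b)$. By Proposition \ref{upper} and Lemma \ref{action}, the second term is asymptotically at most $\Psi(1)-\Psi(b)$. So the difference of the two sides tends to zero, and the event
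\[
\big\{A<a,\quad Y>\gamma_{a,s}(b),\quad Y'<\gamma_{a,s}(1)\big\}
\]
has probability zero. If $U>U'$, this event occurs for any rational $s\in(U',U)$ and any rational $a$ slightly larger than $A$. Hence $U\le U'$ almost surely. The two have the same law, so $U=U'$.

Now let $U_n$ minimize $|\gamma_{I/n,s}(1)-X_I(n)/n|$ over $s\in[0,1]$. We have proved the required convergence at each fixed time $b$. It is uniform in time, because $t-X_I(t)$ is nondecreasing in $t$ and the curves $\gamma_{a,s}$ are continuous.
\end{proof}

\end{document}
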